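\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\operatorname{SL}}

\title{Indecomposable separable models of II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which II$_1$ factors are elementarily equivalent to a separable prime factor: they are exactly the ones that are not McDuff. We also show that every separable II$_1$ factor has a separable elementary extension that is not stably isomorphic to, or even stably bi-embeddable with, a group factor or a group measure space factor. Theorems of this kind were known for ultrapowers, which are nonseparable. We obtain separable models by means of a game of length $\omega_1$.
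\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ultrapowers of II$_1$ factors resist the standard ways of taking a factor apart. They have no Cartan subalgebras, by a theorem of Popa \cite{popa83}. Fang, Ge and Li \cite{FGL} showed that they are \emph{prime}, that is, they are not tensor products of two II$_1$ factors. (We never use ``prime'' in its model-theoretic sense.) Recently Ma \cite{ma}, answering a problem of Kunnawalkam Elayavalli \cite[Problem 39]{KE}, proved that they do not embed into group von Neumann algebras.

The problem addressed in this paper is whether such theorems have separable counterparts. Which II$_1$ factors are elementarily equivalent to a \emph{separable} prime factor? Is every II$_1$ factor elementarily equivalent to a separable factor that does not come from a group or a group action? The L\"owenheim--Skolem theorem does not answer these questions. For instance, the ultrapower of the hyperfinite factor $\R$ is prime, and yet every separable model of its theory is McDuff, that is, tensorially absorbs $\R$.

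We answer both questions. For the first, the obstruction just mentioned is the only one: \emph{a separable II$_1$ factor has a separable prime elementary extension if and only if it is not McDuff} (Corollary \ref{prime}). Thus $L(\mathbb F_2\times\mathbb F_2)$ is elementarily equivalent to a separable prime factor, and so is every non-McDuff factor with property Gamma. For the second, there is no obstruction: \emph{every separable II$_1$ factor has a separable elementary extension that is not stably isomorphic to a twisted group factor, a group measure space factor, or the von Neumann algebra of a compact quantum group} (Theorem \ref{main} and Corollary \ref{groups}). The same extension serves for both results.

Here is the idea. Two players, $\forall$ and $\exists$, build an elementary chain of separable factors. In each round $\forall$ exhibits a decomposition of the current factor. Then $\exists$ adjoins a unitary that is incompatible with it, just as in the proofs for ultrapowers. On its own this achieves nothing, because $\forall$ may decompose the new factor in a different way. However, if he survives $\omega_1$ rounds, two of his decompositions must nearly agree on a finite set. The main work is to choose this finite set so that it controls an \emph{infinite} sequence of elements uniformly. The unitary that refuted the earlier decomposition then refutes the later one as well. For tensor products the control comes from elementarity and a randomization argument. For groups it comes from property (T).

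Several of the ingredients have a history. The closest separable result on tensor products that we know is due to Chifan, Drimbe and Ioana \cite{CDI2}, who found existentially closed factors with no full II$_1$ tensor factor having a diffuse complement. Separable non-group factors go back to Connes \cite{connes75}. Excluding group decompositions by studying embeddings $N\to N\vt N$ is the method of Ioana \cite{ioana} and of Fern\'andez Quero, Ioana and Tan \cite{FIT}. Those papers construct particular factors, whereas here the first-order theory is prescribed in advance. The device of permuting independent symmetries whose Fourier coefficients are more and more spread out is taken from Ma \cite{ma}; we use a version for Schmidt coefficients. Playing property (T) against separability is an idea of Connes \cite{connes80} (see also \cite{ozawa}). For building models by games, see \cite{hodges}.

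We should be clear about what is not proved. Chifan, Drimbe and Ioana \cite[Remark 1.1]{CDI} ask whether every separable II$_1$ factor embeds into \emph{some} group factor. We do not settle this. We rule out only those group factors that embed back into a matrix amplification of a tensor power of our factor and its opposite. We also do not rule out Cartan subalgebras that fail to come from free actions.

The paper is arranged as follows. Section 2 describes the game and gives a criterion for $\exists$ to win it. Sections 3 and 4 verify the criterion for tensor decompositions and for comultiplications respectively. Section 5 assembles the results.

\subsection{Preliminaries, notations, and conventions}

We assume familiarity with II$_1$ factors \cite{BO} and with their basic model theory \cite{FHS2}. We write $\tau$ for the normalized trace, $\|x\|_2=\tau(x^*x)^{1/2}$, and $E_B$ for the trace-preserving conditional expectation onto $B$. \emph{Separable} refers to $\|\cdot\|_2$. An \emph{embedding} is an injective normal $*$-homomorphism, \emph{not necessarily unital}. We write $N\preceq N'$ if $N'$ is an elementary extension of $N$. Throughout, $\U$ is a nonprincipal ultrafilter on $\mathbb N$.

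A \emph{symmetry} is a self-adjoint unitary. A \emph{Bernoulli sequence} is a sequence $(s_n)$ of commuting symmetries such that $\tau(s_{n_1}\cdots s_{n_r})=0$ whenever $r\geq1$ and $n_1<\dots<n_r$. Such a sequence is orthonormal, so it tends to $0$ weakly.

\begin{lemma}\label{conj}
If $(a_n)$ and $(b_n)$ are Bernoulli sequences in a separable II$_1$ factor $N$, then there are a separable $N^+\succeq N$ and a unitary $u\in N^+$ such that $ua_nu^*=b_n$ for all $n$.
\end{lemma}

\begin{proof}
For each $m$, the tuples $(a_n)_{n\leq m}$ and $(b_n)_{n\leq m}$ have the same joint distribution, so some unitary $u_m\in N$ conjugates the first to the second. Let $u=(u_m)\in N^\U$, and let $N^+$ be a separable elementary substructure of $N^\U$ containing $N$ and $u$.
\end{proof}

We use the following standard results.

\begin{fact}[\cite{dixmier, mcduff, FHS3}]\label{central}
Let $Q$ be a separable II$_1$ factor. Then $Q'\cap Q^\U$ is either $\C$ or diffuse, and it is abelian if and only if $Q$ is not McDuff. Among separable II$_1$ factors, being McDuff is preserved by elementary equivalence.
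\end{fact}

\begin{fact}[Popa; see {\cite[Theorem F.12 and Corollary F.14]{BO}}]\label{popa}
Let $B\subseteq P$ be separable tracial von Neumann algebras, and let $S\subseteq pPp$ be a von Neumann subalgebra with unit $p$. Suppose that no corner of $S$ has a nonzero normal $*$-homomorphism into $B$. Then there are an abelian von Neumann subalgebra $D\subseteq S$ with unit $p$ and unitaries $w_n\in D$ such that $\|E_B(xw_ny)\|_2\to0$ for all $x,y\in P$.
\end{fact}

For a II$_1$ factor $N$ and $k\geq1$, set
$$T_k(N):=M_k(\C)\otimes(N\vt N^{\op})^{\vt k},\qquad W_k(N):=T_k(N)\vt T_k(N),$$
and set $W_0(N):=N$. An inclusion $N\subseteq N'$ of II$_1$ factors induces trace-preserving inclusions of all these algebras. The class of algebras that embed into some $T_k(N)$ is closed under opposites, matrix amplifications and tensor products.

\section{The game}

\subsection{Challenges and their markers}

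Fix a separable II$_1$ factor $N_0$. In this section, $N$, $N^+$ and $N'$ denote separable elementary extensions of $N_0$.

A \emph{marker} over $N$ is a triple $(k,\epsilon,z)$, where $k\geq0$, $\epsilon$ is a positive rational, and $z$ is a finite tuple from $W_k(N)$. Suppose that $N\preceq N'$. Markers $(k,\epsilon,z)$ over $N$ and $(k',\epsilon',z')$ over $N'$ are \emph{close} if $k=k'$, $\epsilon=\epsilon'$, the two tuples have the same length, and $\|z_i-z_i'\|_2<\epsilon$ for all $i$.

A \emph{type of challenge} assigns to each $N$ a possibly empty set of objects, called challenges on $N$, each of which comes with a marker over $N$. In practice a challenge is a decomposition of $N$, and its marker is a finite piece of that decomposition.

\begin{df}
An \emph{answer} to a challenge on $N$ is an extension $N^+\succeq N$ with the following property: for every $N'\succeq N^+$, no challenge of the same type on $N'$ has a marker close to that of the given one. A type is \emph{answerable} if all its challenges have answers.
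\end{df}

Given finitely many types, the game is played in rounds $\alpha<\omega_1$, starting from $N_0$. In round $\alpha$, player $\forall$ must name a challenge on $N_\alpha$ of one of these types, and he loses if there is none. Player $\exists$ then chooses a separable $N_{\alpha+1}\succeq N_\alpha$. At a limit ordinal $\alpha$, the factor $N_\alpha$ is the tracial completion of $\bigcup_{\gamma<\alpha}N_\gamma$. It is separable, and it is an elementary extension of each earlier $N_\gamma$ by the elementary chain theorem.

\subsection{A winning strategy}

\begin{prop}\label{game}
Given finitely many answerable types, there is a separable $N\succeq N_0$ that has no challenge of any of these types.
\end{prop}

\begin{proof}
Let $\exists$ always play an answer to the last challenge. It suffices to show that $\forall$ loses in some round. Suppose that he does not, and let $(k_\alpha,\epsilon_\alpha,z_\alpha)$ be the marker of his challenge in round $\alpha$.

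For each $\gamma<\omega_1$ and each $k$, fix a countable dense subset $Z_{\gamma,k}$ of $W_k(N_\gamma)$. If $\alpha$ is a limit ordinal, then $\bigcup_{\gamma<\alpha}W_k(N_\gamma)$ is dense in $W_k(N_\alpha)$. We may therefore choose $f(\alpha)<\alpha$ and a tuple $y_\alpha$ from $Z_{f(\alpha),k_\alpha}$ whose entries are at distance less than $\epsilon_\alpha/2$ from those of $z_\alpha$.

By Fodor's pressing down lemma, $f$ is constant on an uncountable set of limit ordinals. On this set there are only countably many possibilities for $k_\alpha$, $\epsilon_\alpha$, $y_\alpha$ and the type of the challenge. So there are $\alpha<\beta$ for which all four agree. The two markers are then close. Since $N_{\alpha+1}\preceq N_\beta$, this contradicts the fact that $N_{\alpha+1}$ is an answer.
\end{proof}

\section{Tensor decompositions}

\subsection{Sequences controlled by a finite set}

\begin{df}
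Let $G$ be a nonempty finite set of unitaries in a II$_1$ factor $N$, and let $\delta,\epsilon>0$. We say that $G$ \emph{$(\delta,\epsilon)$-controls} $b\in N$ \emph{in $N$} if every contraction $x\in N$ with $\max_{g\in G}\|[x,g]\|_2<\delta$ satisfies $\|[x,b]\|_2\leq\epsilon$.
\end{df}

This says that the formula
$$\sup_{\|x\|\leq1}\min\Big(\delta-\max_{g\in G}\|[x,g]\|_2,\ \|[x,b]\|_2-\epsilon\Big)$$
has value at most $0$. Hence control persists in elementary extensions of $N$.

\begin{lemma}\label{scalar}
Let $Q$ be a separable II$_1$ factor that is not McDuff, and let $\eta>0$. Then there are a finite set $G$ of unitaries in $Q$, a number $\delta_0>0$ and a Bernoulli sequence $(b_n)$ in $Q$ such that $G$ $(\delta_0,\eta)$-controls every $b_n$ in $Q$.
\end{lemma}

\begin{proof}
If $Q'\cap Q^\U=\C$, there are $G$ and $\delta_0$ such that every contraction $x$ with $\max_{g\in G}\|[x,g]\|_2<\delta_0$ is within $\eta/2$ of a scalar. Any Bernoulli sequence then works.

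Otherwise $Q'\cap Q^\U$ is abelian and diffuse, by Fact \ref{central}. Because it is abelian, there are $G$ and $\delta_0$ such that $\|[x,y]\|_2\leq\eta$ for all contractions $x,y$ whose commutators with the elements of $G$ have $2$-norm less than $\delta_0$. So it is enough to construct a Bernoulli sequence with $\max_{g\in G}\|[b_n,g]\|_2<\delta_0$ for all $n$.

Choose a symmetry $c\in Q'\cap Q^\U$ of trace zero. Since $Q$ is a factor, $E_Q(c)=0$. Suppose that $b_1,\dots,b_n$ have been chosen, and let $p$ range over the minimal projections of the algebra they generate. Each $cp$ is a trace-zero symmetry of $(pQp)^\U$, so it lifts to a sequence of trace-zero symmetries of $pQp$. Summing over $p$, we represent $c$ by symmetries $c_m\in Q$ that commute with every $p$ and satisfy $\tau(c_mp)=0$. For $\U$-almost every $m$ we may take $b_{n+1}=c_m$.
\end{proof}

The next lemma shows that control survives tensoring with an arbitrary algebra. Its proof needs no description of the central sequences of a tensor product. We simply replace the coefficients from the other algebra by random signs.

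\begin{lemma}\label{tensor}
Let $Q$ be a separable II$_1$ factor that is not McDuff, and let $\epsilon>0$. Then there are a finite set $G$ of unitaries in $Q$, a number $\delta>0$ and a Bernoulli sequence $(b_n)$ in $Q$ such that, for every II$_1$ factor $P$, the set $G$ $(\delta,\epsilon)$-controls every $b_n$ in $P\vt Q$.
\end{lemma}

\begin{proof}
Choose $L$ with $2\sqrt3/L\leq\epsilon/6$. Apply Lemma \ref{scalar} with $\eta=\epsilon/(6L)$ to get $G$, $\delta_0$ and $(b_n)$. Then choose $\delta>0$ with $2|G|^{1/2}\delta/\delta_0\leq\epsilon/6$. Fix $b=b_n$.

If $g$ is unitary, then $\|[x^*,g]\|_2=\|[x,g]\|_2$. Taking real and imaginary parts, it therefore suffices to prove that $\|[x,b]\|_2\leq\epsilon/2$ for every self-adjoint contraction $x\in P\vt Q$ with $\max_{g\in G}\|[x,g]\|_2<\delta$. By Kaplansky's density theorem, we may assume that $x=\sum_ia_i\otimes x_i$ is a finite sum. We may take the $a_i$ self-adjoint and orthonormal. The $x_i$ are then self-adjoint, and
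$$\sum_ix_i^2=(\tau\otimes\id)(x^2)\leq1.$$

Let $X=\sum_i\sigma_ix_i\in Q$, where the $\sigma_i$ are independent uniformly distributed signs. For every $y\in Q$,
\begin{equation}\label{random}
\E\|[X,y]\|_2^2=\sum_i\|[x_i,y]\|_2^2=\|[x,1\otimes y]\|_2^2.
\end{equation}
Since $|\tau(x_ix_jx_ix_j)|\leq\tau(x_i^2x_j^2)$, expanding the fourth power gives
$$\E\,\tau(X^4)\leq3\sum_{i,j}\tau(x_i^2x_j^2)\leq3.$$
Let $f(s)=\max(-L,\min(s,L))$ and $Y=f(X)$. Then $\|Y\|\leq L$, and
\begin{equation}\label{tail}
\E\|X-Y\|_2^2\leq L^{-2}\,\E\,\tau(X^4)\leq3L^{-2}.
\end{equation}
Moreover, $\|[Y,g]\|_2\leq\|[X,g]\|_2$ for every $g$. Indeed, the squares of these norms are the integrals of $|f(s)-f(t)|^2$ and $|s-t|^2$ against the joint spectral measure, at the vector $g$, of left and right multiplication by $X$.

By \eqref{random} and Markov's inequality, the event $\max_{g\in G}\|[X,g]\|_2\geq L\delta_0$ has probability at most $|G|\delta^2/(L\delta_0)^2$. On this event we use the trivial bound $\|[Y,b]\|_2\leq2L$. Off this event, Lemma \ref{scalar} applies to $Y/L$ and gives $\|[Y,b]\|_2\leq L\eta$. Hence
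$$\E\|[Y,b]\|_2^2\leq L^2\eta^2+4|G|\delta^2/\delta_0^2.$$
Combining this with \eqref{random} and \eqref{tail}, we get
$$\|[x,b]\|_2\leq\frac{2\sqrt3}{L}+L\eta+\frac{2|G|^{1/2}\delta}{\delta_0}\leq\frac\epsilon2.\qedhere$$
\end{proof}

\subsection{Answering a tensor decomposition}

\begin{df}
A \emph{tensor challenge} on $N$ consists of:
\begin{enumerate}
\item a decomposition $N=P\vt Q$ into II$_1$ factors;
\item tuples of unitaries $F$ from $P$ and $G$ from $Q$, of the same length, and a rational $\delta>0$;
\item Bernoulli sequences $(a_n)$ in $P$ and $(b_n)$ in $Q$ such that, in $N$, the tuple $F$ $(\delta,\frac15)$-controls every $a_n$ and the tuple $G$ $(\delta,\frac15)$-controls every $b_n$.
\end{enumerate}
Its marker is $(0,\delta/2,(F,G))$.
\end{df}

By Lemma \ref{tensor}, every decomposition of $N$ into two non-McDuff II$_1$ factors is part of a tensor challenge. (Decrease $\delta$ and repeat entries of the tuples if necessary.)

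\begin{prop}\label{answertensor}
Tensor challenges are answerable.
\end{prop}

\begin{proof}
Given a tensor challenge as above, use Lemma \ref{conj} to find $N^+\succeq N$ and a unitary $u\in N^+$ with $ua_nu^*=b_n$ for all $n$. Suppose that $N'\succeq N^+$ has a tensor challenge with a close marker. Write its decomposition as $N'=P_1\vt Q_1$.

Each $g\in G$ is at distance less than $\delta/2$ from an element of $Q_1$. So every unitary $x\in P_1$ satisfies $\max_{g\in G}\|[x,g]\|_2<\delta$. As $N\preceq N'$, the tuple $G$ still controls $b_n$ in $N'$, and therefore $\|xb_nx^*-b_n\|_2\leq\frac15$. The commutant of $P_1$ in $N'$ is $Q_1$, so $b_n':=E_{Q_1}(b_n)$ lies in the closed convex hull of the elements $xb_nx^*$. Thus $\|b_n-b_n'\|_2\leq\frac15$ for all $n$. In the same way, $a_n':=E_{P_1}(a_n)$ satisfies $\|a_n-a_n'\|_2\leq\frac15$ for all $n$.

Choose a contraction $v=\sum_{i=1}^lp_i\otimes q_i$, with $p_i\in P_1$ and $q_i\in Q_1$, such that $\|u-v\|_2\leq\frac15$. Then
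$$1=\tau(ua_nu^*b_n)\leq\frac45+|\tau(va_n'v^*b_n')|\leq\frac45+\sum_{i,j}|\tau(p_ia_n'p_j^*)|\,|\tau(q_iq_j^*b_n')|.$$
The last sum tends to $0$, because $a_n'\to0$ weakly. This is a contradiction.
\end{proof}

\section{Comultiplications}

In this section we fix $\Lambda=\SL_3(\mathbb Z)$ and $S=L(\Lambda)$, with canonical unitaries $\lambda_g$. The algebra $S$ is a nonamenable II$_1$ factor. We assume that $S\subseteq N_0$ unitally.

\subsection{Rigidity}

Since $\Lambda$ has property (T) \cite{BHV}, there are a finite set $K\subseteq\Lambda$ containing the identity and a constant $\kappa>0$ with the following property. In every unitary representation $\pi$ of $\Lambda$, every vector $\xi$ is within $\kappa\max_{g\in K}\|\pi(g)\xi-\xi\|$ of an invariant vector. The next lemma is the usual consequence of this, stated for maps that need not be unital.

\begin{lemma}\label{rigid}
Let $\rho,\rho'$ be embeddings of $S$ into a tracial von Neumann algebra $W$. If $\|\rho(\lambda_g)-\rho'(\lambda_g)\|_2\leq\epsilon$ for all $g\in K$, then $\|\rho(x)-\rho'(x)\|_2\leq(2\kappa+2)\epsilon$ for every contraction $x\in S$.
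\end{lemma}

\begin{proof}
Let $p=\rho(1)$ and $p'=\rho'(1)$. Let $\Lambda$ act on $pL^2(W)p'$ by $\pi(g)\xi=\rho(\lambda_g)\xi\rho'(\lambda_g)^*$. For $g\in K$,
$$\|\pi(g)(pp')-pp'\|_2=\|p(\rho(\lambda_g)-\rho'(\lambda_g))p'\|_2\leq\epsilon.$$
So there is an invariant vector $\xi$ with $\|\xi-pp'\|_2\leq\kappa\epsilon$. As $\|p-p'\|_2\leq\epsilon$, the vector $\xi$ is within $(\kappa+1)\epsilon$ of both $p$ and $p'$. By linearity and normality, $\rho(x)\xi=\xi\rho'(x)$ for all $x\in S$. Hence $\rho(x)-\rho'(x)=\rho(x)(p-\xi)+(\xi-p')\rho'(x)$, and the estimate follows.
\end{proof}

\subsection{Splittings}

A bounded sequence $(z_n)$ in a tensor product $P_1\vt P_2$ of von Neumann algebras \emph{escapes} if
$$(\varphi\otimes\id)(z_n)\to0\quad\text{and}\quad(\id\otimes\psi)(z_n)\to0$$
strongly, for all normal functionals $\varphi$ on $P_1$ and $\psi$ on $P_2$. It is enough to check this for functionals spanning norm-dense subspaces of the preduals. If $\iota_1$ and $\iota_2$ are embeddings of $P_1$ and $P_2$, then $\iota_1\otimes\iota_2$ takes escaping sequences to escaping sequences.

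\begin{df}
A \emph{splitting} of $N\succeq N_0$ consists of an embedding $\Delta:N\to W_k(N)=T_k(N)\vt T_k(N)$ for some $k\geq1$, a unital abelian von Neumann subalgebra $D\subseteq S$, and unitaries $w_n\in D$ such that $(\Delta(w_n))$ escapes.
\end{df}

Fix a splitting, and write $T=T_k(N)$ and $t=\tau(\Delta(1))>0$. Since $N$ is a factor, $\tau\circ\Delta=t\tau$. For $z\in L^2(T)\otimes L^2(T)$, put
$$\|z\|_\vee:=\sup\{|\langle z,\xi\otimes\xi'\rangle|:\|\xi\|_2,\|\xi'\|_2\leq1\}.$$
This is the largest Schmidt coefficient of $z$. It is at most $\|z\|_2$, it satisfies $\|z^*\|_\vee=\|z\|_\vee$, and it does not change when $T$ is enlarged. We say that $y$ has \emph{rank at most $r$} if it is a sum of $r$ elementary tensors. In that case the Schmidt decomposition of $y$ gives
\begin{equation}\label{rank}
|\langle y,z\rangle|\leq\sqrt r\,\|y\|_2\,\|z\|_\vee.
\end{equation}

\begin{lemma}\label{spread}
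For every finite-dimensional unital $*$-subalgebra $D_0\subseteq D$ and every $\eta>0$, there are a symmetry $s\in D$ and a self-adjoint $x\in D$ such that
$$E_{D_0}(s)=0,\qquad\tau(sx)\geq\tfrac16,\qquad\|x\|_2\leq\sqrt2,\qquad\|\Delta(x)\|_\vee\leq\eta.$$
\end{lemma}

\begin{proof}
Put $z_n=\Delta(w_n)$. Since $(z_n)$ escapes, we have $\|(e\otimes1)z_n\|_2\to0$ and $\|(1\otimes e)z_n\|_2\to0$ for every finite-rank projection $e$ on $L^2(T)$. In particular $z_n\to0$ weakly, and hence $w_n\to0$ weakly. It follows that $D$ is diffuse.

Choose $m$, and then $\gamma>0$, such that
$$m^{-1/2}+\sqrt m\,\gamma\leq\eta,\qquad m\gamma\leq1,\qquad\sqrt m\,\gamma\leq\tfrac1{15}.$$
After passing to a subsequence, we may assume that there are mutually orthogonal finite-rank projections $e_1,\dots,e_m$, and mutually orthogonal finite-rank projections $f_1,\dots,f_m$, such that for $l<i\leq m$,
$$\|z_i-(e_i\otimes f_i)z_i\|_2\leq\gamma,\qquad|\tau(w_iw_l^*)|\leq\gamma,\qquad\|E_{D_0}(w_i)\|_2\leq\gamma,$$
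with the first and third inequalities also holding for $i=1$. Indeed, at step $i$ put $e=\sum_{l<i}e_l$ and $f=\sum_{l<i}f_l$. Go far enough along the sequence that the last two inequalities hold and $z_i$ is within $\gamma/2$ of $((1-e)\otimes(1-f))z_i$. Then take $e_i\leq1-e$ and $f_i\leq1-f$ large enough.

For $\zeta\in\mathbb T^m$, let $x_\zeta$ be the real part of $m^{-1/2}\sum_{i\leq m}\zeta_iw_i$. Regarded as a Hilbert--Schmidt operator, $\sum_i\zeta_i(e_i\otimes f_i)z_i$ is block diagonal with blocks of norm at most $1$. So for every $\zeta$,
$$\|\Delta(x_\zeta)\|_\vee\leq m^{-1/2}+\sqrt m\,\gamma\leq\eta,\qquad\|x_\zeta\|_2^2\leq1+m\gamma\leq2,\qquad\|E_{D_0}(x_\zeta)\|_2\leq\tfrac1{15}.$$

Now choose $\zeta$ uniformly at random, and regard $D$ as an algebra of functions. At almost every point, $x_\zeta$ is distributed as $V=m^{-1/2}\sum_i\operatorname{Re}\zeta_i$. We have $\E V^2=\frac12$ and $\E V^4\leq\frac34$, so H\"older's inequality gives
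$$\E|V|\geq\frac{(\E V^2)^{3/2}}{(\E V^4)^{1/2}}\geq\frac1{\sqrt6}>\frac25.$$
Fix $\zeta$ such that $x=x_\zeta$ satisfies $\|x\|_1\geq\frac25$.

For each minimal projection $p\in D_0$, let $\mu_p$ be a median of $x$ on $p$. As $D$ is diffuse, there is a projection $q_p\leq p$ in $D$, of trace $\tau(p)/2$, such that $x\geq\mu_p$ on $q_p$ and $x\leq\mu_p$ on $p-q_p$. Put $s=\sum_p(2q_p-p)$ and $\mu=\sum_p\mu_pp$. Then $E_{D_0}(s)=0$ and $\tau(sx)=\tau(s(x-\mu))=\|x-\mu\|_1$. Also
$$\|\mu\|_1\leq\|E_{D_0}(\mu-x)\|_1+\|E_{D_0}(x)\|_1\leq\|x-\mu\|_1+\tfrac1{15}.$$
Therefore $\frac25\leq\|x\|_1\leq2\tau(sx)+\frac1{15}$, which gives $\tau(sx)\geq\frac16$.
\end{proof}

\subsection{Answering a splitting}

A \emph{splitting challenge} is a splitting together with a rational $\epsilon>0$ such that $(2\kappa+2)\epsilon\leq\sqrt t/100$. Its marker is $(k,\epsilon,(\Delta(\lambda_g))_{g\in K})$.

\begin{prop}\label{answersplit}
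Splitting challenges are answerable.
\end{prop}

\begin{proof}
We recursively construct a Bernoulli sequence $(s_j)$ in $D$. Let $s_1$ be any symmetry in $D$ of trace zero. Given $s_1,\dots,s_j$, use Kaplansky's density theorem to choose a contraction $y_j$ in the algebraic tensor product $T\otimes T$ with $\|\Delta(s_j)-y_j\|_2\leq1/j$. Say that $y_j$ has rank at most $r_j\geq1$. Now apply Lemma \ref{spread} to the algebra generated by $s_1,\dots,s_j$, with $\eta=1/(j\sqrt{r_j})$, and call the resulting elements $s_{j+1}$ and $x_{j+1}$.

By Lemma \ref{conj}, there are a separable $N^+\succeq N$ and a unitary $u\in N^+$ such that $us_ju^*=s_{j+1}$ for all $j$. We claim that $N^+$ is an answer.

Suppose that $N'\succeq N^+$ has a splitting challenge with a close marker, and let $\Delta':N'\to W_k(N')$ be its embedding. Put $\delta=\sqrt t/100$. Lemma \ref{rigid}, applied inside $W_k(N')$, gives
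$$\|\Delta(s_j)-\Delta'(s_j)\|_2\leq\delta\quad\text{for all }j.$$
Choose a contraction $v$ in the algebraic tensor product $T_k(N')\otimes T_k(N')$ with $\|\Delta'(u)-v\|_2\leq\delta$. Say that $v$ has rank at most $l$. Since $\Delta'(s_{j+1})=\Delta'(u)\Delta'(s_j)\Delta'(u)^*$, we obtain
$$\|\Delta(s_{j+1})-vy_jv^*\|_2\leq4\delta+\frac1j.$$
The contraction $vy_jv^*$ has rank at most $l^2r_j$, and $\|\Delta(x_{j+1})\|_2\leq\sqrt{2t}$. So \eqref{rank} yields
$$\frac t6\leq\langle\Delta(s_{j+1}),\Delta(x_{j+1})\rangle\leq\frac lj+\Big(4\delta+\frac1j\Big)\sqrt{2t}.$$
Letting $j\to\infty$ gives $\frac16\leq\frac{4\sqrt2}{100}$, which is false.
\end{proof}

\section{Indecomposable models}

\subsection{The main theorem}

\begin{thm}\label{main}
Every separable II$_1$ factor $M$ has a separable elementary extension $N$ with the following two properties.
\begin{enumerate}
\item If $N=P\vt Q$ for II$_1$ factors $P$ and $Q$, then $P$ or $Q$ is McDuff.
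\item Let $P$ be one of the following:
\begin{enumerate}
\item a twisted crossed product $B\rtimes_{\sigma,c}\Gamma$, where $\sigma$ is a trace-preserving action of a countable group $\Gamma$ on an amenable tracial von Neumann algebra $B$ and $c$ is a scalar $2$-cocycle;
\item the von Neumann algebra $L^\infty(\mathbb G)$ of a compact quantum group.
\end{enumerate}
If $P$ embeds into $T_k(N)$ for some $k$, then $N$ does not embed into $M_r(P)$ for any $r$.
\end{enumerate}
\end{thm}

\begin{proof}
The group $\Lambda$ is residually finite, so $S$ embeds unitally into $\R^\U$, and hence into $M^\U$. Let $N_0$ be a separable elementary substructure of $M^\U$ containing $M$ and $S$. By Propositions \ref{game}, \ref{answertensor} and \ref{answersplit}, there is a separable $N\succeq N_0$ that has no tensor challenge and no splitting. Property (1) follows from Lemma \ref{tensor}.

For (2), suppose that $P$ embeds into some $T_k(N)$ and that $\theta:N\to M_r(P)$ is an embedding. In each case we produce a splitting of $N$.

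In case (a), $M_r(P)$ is again an algebra of the same form, and it embeds into some $T_{k'}(N)$. So we may assume that $r=1$. Let $v_g$ and $\ell_g$ be the canonical unitaries of $P$ and $L(\Gamma)$. There are trace-preserving embeddings
$$\Phi:P\to P\vt L(\Gamma),\quad bv_g\mapsto bv_g\otimes\ell_g,$$
$$L(\Gamma)\to P^{\op}\vt P,\quad\ell_g\mapsto(v_g^*)^{\op}\otimes v_g;$$
in the second map the cocycle cancels against its conjugate. Every nonzero corner of $S$ is a nonamenable factor, so it has no nonzero normal $*$-homomorphism into $B$. By Fact \ref{popa}, there are an abelian $D\subseteq S$ and unitaries $w_n\in D$ such that $b_{n,g}:=E_B(\theta(w_n)v_g^*)$ tends to $0$ in $\|\cdot\|_2$ for every $g$.

Slicing $\Phi(\theta(w_n))$ by the functional $\tau(\,\cdot\,\ell_g^*)$ gives $b_{n,g}v_g$. Slicing it by $\tau(\,\cdot\,v_g^*b)$, for $b\in B$, gives $\tau(b_{n,g}b)\ell_g$. These functionals span dense subspaces of the two preduals, so $(\Phi(\theta(w_n)))$ escapes. Both $P$ and $L(\Gamma)$ embed into $T_{k'}(N)$ for all large $k'$. Composing $\Phi\circ\theta$ with the tensor product of two such embeddings gives a splitting.

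In case (b), let $\Phi:P\to P\vt P$ be the comultiplication, and let $h$ be the Haar state, which is faithful on $P$. Consider the functionals $\varphi=h(\,\cdot\,a)$, where $a$ is a linear combination of matrix coefficients of irreducible representations. They form a dense subspace of the predual. By the orthogonality relations \cite{woronowicz}, the normal maps $(\varphi\otimes\id)\circ\Phi$ and $(\id\otimes\varphi)\circ\Phi$ have finite rank. It follows that
$$\id\otimes\Phi:M_r(P)\to M_r(P)\vt P$$
takes bounded weakly null sequences to escaping sequences. Fix $g\in\Lambda$ of infinite order, let $D$ be generated by $\lambda_g$, and put $w_n=\lambda_g^n$. Then $\theta(w_n)\to0$ weakly. Embedding $M_r(P)$ and $P$ into a common $T_{k'}(N)$, we again obtain a splitting.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{prime}
For a separable II$_1$ factor $M$, the following are equivalent:
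\begin{enumerate}
\item $M$ is not McDuff;
\item $M$ has a separable prime elementary extension;
\item $M$ is elementarily equivalent to a separable prime factor.
\end{enumerate}
\end{cor}

\begin{proof}
Assume (1), and let $N$ be as in Theorem \ref{main}. By Fact \ref{central}, $N$ is not McDuff, so it has no McDuff tensor factor. By Theorem \ref{main}(1), $N$ is prime. Thus (1) implies (2), and (2) clearly implies (3). Finally, a McDuff factor is not prime, so (3) implies (1) by Fact \ref{central}.
\end{proof}

Call two II$_1$ factors \emph{stably bi-embeddable} if each embeds into a matrix algebra over the other. This holds if they are stably isomorphic. By the basic construction, it also holds if one is a finite index subfactor of an amplification of the other. Theorem \ref{main}(2), with $B=\C$ and with $B=L^\infty(X)$, gives the following.

\begin{cor}\label{groups}
Every separable II$_1$ factor has a separable elementary extension that is not stably bi-embeddable with any twisted group factor, with the group measure space factor of any probability measure preserving action, or with any II$_1$ factor of the form $L^\infty(\mathbb G)$ for a compact quantum group $\mathbb G$.
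\end{cor}

These models are plentiful.

\begin{cor}
Every separable II$_1$ factor $M$ has continuum many pairwise nonisomorphic separable elementary extensions satisfying the conclusions of Theorem \ref{main}.
\end{cor}

\begin{proof}
We argue as in \cite{FHS3}. There is a family of continuum many separable II$_1$ factors, each embedding unitally into $\R^\U$, of which at most countably many embed unitally into any one separable II$_1$ factor \cite{NPS, FHS3}. Each member of this family lies in a separable elementary extension of $M$. Apply Theorem \ref{main} to these extensions. Each isomorphism class obtained accounts for only countably many members of the family.
\end{proof}

\subsection{Two remaining questions}

The pressing down argument requires the marker of a challenge on $N$ to lie in an algebra built from $N$. An embedding of $N$ into an arbitrary $L(\Gamma)$ gives a marker in $L(\Gamma)\vt L(\Gamma)$ instead. This is why our method stops short of the question in \cite[Remark 1.1]{CDI}.

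A general Cartan subalgebra presents a different difficulty. The associated equivalence relation need not come from a free action, and then we have no comultiplication to which Lemma \ref{rigid} could be applied.

\begin{question}
Does every separable II$_1$ factor have a separable elementary extension with no Cartan subalgebra?
\end{question}

\end{document}
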